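# Elementary equivalence and HNN extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a double HNN extension of $\mathbb Z^2$ whose von Neumann algebra $M$ is a II$_1$ factor with pairwise non elementarily equivalent amplifications. In particular $M$ and $M_2(M)$ have no isomorphic ultrapowers, which answers a question of Farah, Hart and Sherman. We also show that the first-order theory of a non-amenable Baumslag–Solitar factor $L(BS(m,n))$ determines $|m/n|^{\pm1}$.

**Résumé.** Nous construisons une extension HNN double de $\mathbb Z^2$ dont le facteur a des amplifications deux à deux non élémentairement équivalentes. Nous montrons aussi que la théorie du premier ordre d'un facteur de Baumslag–Solitar non moyennable détermine $|m/n|^{\pm1}$.

## Introduction

Two II$_1$ factors are *elementarily equivalent*, written $M\equiv N$, if they have isomorphic ultrapowers. Much of what a group factor $L\Gamma$ remembers about $\Gamma$ is hard to see in its ultrapowers. Property Gamma and the McDuff property do survive [FHS]. Boutonnet, Chifan and Ioana [BCI] found continuum many non-equivalent McDuff factors, and Chifan, Ioana and Kunnawalkam Elayavalli [CIK] found two non-equivalent full factors.

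Since Popa's work [Po2], many factors $M$ are known which are isomorphic to none of their amplifications $M^r$, $r\ne1$. Farah, Hart and Sherman [FHS] asked whether the *first-order fundamental group* $\{r>0: M^r\equiv M\}$ can be a proper subgroup of $\mathbb R_+^*$; see also the survey [GH]. To our knowledge, no factor with $M\not\equiv M_2(M)$ was known. Our main aim is to give a factor whose first-order fundamental group is trivial.

Stalder [Sta] showed that asymptotic commutation in an HNN extension can be read from chains of central elements of the base, linked by stable letters, and from the subtrees that these elements fix. In $BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle$, the chains $a^{m^k},a^{m^{k-1}n},\dots,a^{n^k}$ are arbitrarily long, and this gives inner amenability. The elements $a,b,ab$ in our first theorem resemble a short chain. Our second concerns the long ones.

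All groups are countable, and von Neumann algebras have separable predual, with the exception of ultraproducts and their subobjects. We identify a group element with its canonical unitary.

**Theorem 0.1.** *Let*
$$\Gamma=\langle a,b,s,t\mid ab=ba,\ sas^{-1}=b,\ tat^{-1}=ab\rangle$$
*and $M=L\Gamma$. Then $M$ is a full II$_1$ factor, and $M^r\equiv M^{r'}$ only if $r=r'$. In particular, every ultrapower of $M$ has trivial fundamental group.*

**Theorem 0.2.** *Let $2\le|m|<|n|$ and $2\le|m'|<|n'|$. If $L(BS(m,n))\equiv L(BS(m',n'))$, then $|m/n|=|m'/n'|$.*

Meesschaert and Vaes [MV] reached the latter conclusion for stably isomorphic factors. Our proofs also give the following.

**Corollary 0.3.** *There are continuum many pairwise non elementarily equivalent full II$_1$ factors. The same holds for non-McDuff II$_1$ factors with property Gamma.*

We claim no priority for the count of full factors alone. The point is that the amplifications of one factor already realise it.

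The difficulty in Theorem 0.1 is that an isomorphism $M^\omega\cong N^\omega$ provides only approximate subalgebras of $N$, to which rigidity theory does not apply. The chain $a,b,ab$ lets us recognise the *group* $\langle a\rangle$ inside $M$ by finitely many equations. An approximate copy of a discrete group can be rounded to a true group. As this group is abelian, it then yields a true subalgebra of $N$.

**Structure of the article.** Section 1 collects the results we quote. Section 2 computes commutants from the Bass–Serre tree. Theorem 0.1 is proved in Section 3, and the two other statements in Section 4.

**Credits.** Lemma 2.1 resembles the link between inner amenability and unbounded fixed subtrees in [Sta, Proposition 0.3]. Lemma 2.4 is the linearity test of [BLR], with the Fourier proof of [BCHKS]. The spectral gap and doubling arguments of Section 3 are Popa's [Po3, Po4]; they were applied to amalgams and HNN extensions in [IPP, CH, FV]. Section 4 relies on the equivalence relation introduced in [MV].

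## 1. Preliminaries

**Ultrapowers.** Elementarily equivalent factors have isomorphic ultrapowers along a common ultrafilter $\omega$ [BBHU, Theorem 5.7]. After taking a further ultrapower, we may assume that $\omega$ is countably incomplete. We fix numbers $\varepsilon_i>0$ tending to $0$ along $\omega$. All limits in $i$ are taken along $\omega$, and "most $i$" refers to a set in $\omega$.

For uniformly bounded sets $S_i$, we write $\prod S_i$ for the set of classes of families $(x_i)$ with $x_i\in S_i$. When $S_i=S$ we write $S^\omega$. We shall often use two remarks.

- **(U)** Let $\varphi_i\ge0$ be uniformly bounded functions on $S_i$. If $\varphi_i(x_i)\to0$ for every choice of $x_i\in S_i$, then $\sup\varphi_i\to0$.
- **(C)** If $\mathcal G_i\subset N_i$ are groups of unitaries, the commutant of $\prod\mathcal G_i$ in $\prod_\omega N_i$ is $\prod_\omega(\mathcal G_i'\cap N_i)$. Indeed, $\|x-E_{\mathcal G_i'\cap N_i}(x)\|_2\le\sup_{w\in\mathcal G_i}\|[x,w]\|_2$.

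**Intertwining.** Let $M$ be a II$_1$ factor. We regard it as a corner of $\mathcal M=M\bar\otimes B(\ell^2)$, with $\operatorname{Tr}(1_M)=1$. Thus $M^r=p\mathcal Mp$ when $\operatorname{Tr}p=r$.

Let $q\in\mathcal M$ be a finite projection, and let $C\subset q\mathcal Mq$ and $D\subset M$ be abelian. We write $C\prec D$ if there are a projection $f\in D$, a normal unital homomorphism $\varphi:C\to Df$ and a non-zero partial isometry $v\in q\mathcal Mf$ such that $xv=v\varphi(x)$ for all $x\in C$.

Suppose that $M=L\Gamma$. A $\Gamma$-set $Z$ gives the $M$-bimodule $\mathcal H_Z=\ell^2(Z\times\Gamma)$, where $g(\zeta,h)g'=(g\zeta,ghg')$. It is a direct sum of bimodules $L^2\langle M,e_{LS}\rangle$, with $S$ a stabiliser. We need two standard facts.

- If all stabilisers are amenable, then $\mathcal H_Z$ is weakly contained in the coarse bimodule.
- Let $D=LH$, and suppose that all stabilisers are conjugate into $H$. If $q(\mathcal H_Z\otimes L^2(B(\ell^2)))q$ contains a non-zero $C$-central vector, then $C\prec D$ [Po3, Theorem 2.1].

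**Approximate representations.** The *defect* of a map $\pi$ from a group to a unitary group is $\sup_{g,h}\|\pi(gh)-\pi(g)\pi(h)\|_2$. The next theorem, of De Chiffre, Ozawa and Thom, extends one of Gowers and Hatami.

**Theorem 1.1** [DOT]**.** *There is a universal constant $c$ with the following property. Let $G$ be amenable, let $p\in\mathcal M$ be a finite projection, and let $\pi:G\to\mathcal U(p\mathcal Mp)$ have defect less than $\varepsilon$. Then there are a projection $q\in\mathcal M$ and a homomorphism $\rho:G\to\mathcal U(q\mathcal Mq)$ such that $\|\rho(g)-\pi(g)\|_2\le c\varepsilon$ for all $g$.*

In [DOT], $\pi$ and $\rho$ are compared through a partial isometry whose supports are $O(\varepsilon)$-close to $p$ and $q$. Extending it to a unitary of $\mathcal M$ and conjugating $\rho$ gives the form above.

**Free products.** Let $N$ be a II$_1$ factor and $\mathcal K=(L^2N\otimes L^2N)^{\oplus\infty}$. The algebra $N*L\mathbb F_\infty$ is generated by $N$ and a free semicircular family $(S_j)$. For each infinite set $J$ of indices, the spaces $NS_jN$ with $j\in J$ span a copy of $\mathcal K$.

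Suppose that a vector $\eta$ of this copy satisfies $\|x\eta\|,\|\eta x\|\le c\|x\|_2$ for all $x\in N$. Then $\eta$ is an element of $N*L\mathbb F_\infty$ of operator norm at most $2c$, because it acts on the Fock space as the sum of a creation and an annihilation operator ([Shl]; see [KV, Section 3]).

By [Po1], the algebra $N*L\mathbb F_\infty$ embeds in an ultrapower of $N$, by a map extending the diagonal embedding of $N$.

## 2. Fixed subtrees and commutants

**Lemma 2.1.** *Let a group $\Lambda$ act on a tree without inversions and with abelian vertex stabilisers. Let $e$ be an edge, and let $\Lambda_0$ be the subgroup generated by the stabilisers of its two ends. Assume that $\Lambda_0$ is non-amenable and is generated by a finite set $F_0$. Then there is $K>0$ such that*
$$\|x-E_{L\Lambda_e}(x)\|_2\le K\sum_{u\in F_0}\|[x,u]\|_2\qquad(x\in L\Lambda).$$
*Moreover $F_0'\cap(L\Lambda)^\omega=(L\Lambda_e)^\omega$.*

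*Proof.* The group $\Lambda_e$ is central in $\Lambda_0$. Hence it is the stabiliser of every edge of the subtree $\Lambda_0e$. Let $g\notin\Lambda_e$, and let $Z$ be its centraliser in $\Lambda_0$. We claim that $Z$ is amenable.

If $g$ is hyperbolic, then $Z$ preserves its axis and acts on it with abelian kernel, which proves the claim.

Let $g$ be elliptic. If some $k\in Z$ were hyperbolic, its axis would lie in the two $k$-invariant subtrees $\operatorname{Fix}(g)$ and $\Lambda_0e$. This would force $g\in\Lambda_e$. So $Z$ consists of elliptic elements, and each finitely generated subgroup of $Z$ fixes a vertex [Ser, I.6.5]. Thus $Z$ is abelian.

The conjugation representation of $\Lambda_0$ on $\ell^2(\Lambda\setminus\Lambda_e)$ is therefore weakly contained in the regular representation. It has no almost invariant vectors, which is the stated inequality. The last assertion follows, since $F_0$ commutes with $\Lambda_e$. ∎

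The group $\Lambda_0$ is the amalgam of the two vertex stabilisers over $\Lambda_e$. It contains $\mathbb F_2$ as soon as the two indices are at least $2$ and $3$.

**Example 2.2.** For $BS(m,n)$ with $2\le|m|<|n|$, the lemma applies with $F_0=\{a,tat^{-1}\}$ and $\Lambda_e=\langle a^n\rangle$.

From here to the end of Section 3, $\Gamma$ and $M$ are as in Theorem 0.1. We put
$$H=\langle a,b\rangle\cong\mathbb Z^2,\qquad D=LH,\qquad A=L\langle a\rangle .$$
The group $\Gamma$ acts on its Bass–Serre tree $T$, with vertex set $\Gamma/H$ and base vertex $o=H$. The edge stabilisers are the conjugates of $\langle a\rangle$. In particular, $H\cap gHg^{-1}$ is cyclic for $g\notin H$.

**Example 2.3.** For the edge joining $o$ to $s^{-1}o$, the lemma applies with $F_0=\{a,b,s^{-1}as\}$ and $\Lambda_e=\langle a\rangle$. Hence $F_0'\cap M^\omega=A^\omega$. It follows that $M'\cap M^\omega\subset A^\omega\cap sA^\omega s^*=\mathbb C$, so $M$ is a full II$_1$ factor.

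With this set $F_0$, define for a unitary $w$ of $M$ or $M^\omega$
$$\Phi(w)=\|twt^*-w\,sws^*\|_2+\sum_{u\in F_0}\|[w,u]\|_2 .$$

**Lemma 2.4.** *The zero set of $\Phi$ in $\mathcal U(M^\omega)$ is the abelian group $\mathbf G=\langle a\rangle^\omega$. Distinct elements of $\mathbf G$ are at distance $\sqrt2$. There is $\delta_0>0$ such that every unitary $w\in M^\omega$ with $\Phi(w)\le\delta_0$ is within $1/10$ of $\mathbf G$.*

*Proof.* Clearly $\Phi$ vanishes on $\langle a\rangle$, and distinct powers of $a$ are orthogonal. Let $w\in\mathcal U(M)$ and $\delta=\Phi(w)$. Write $x=E_A(w)=\sum_kx_ka^k$. Then $\|w-x\|_2\le K\delta$, so
$$\operatorname{Re}\tau(x\cdot sxs^*\cdot tx^*t^*)\ge1-\delta^2/2-3K\delta .$$
We have $a^jb^k(ab)^{-l}=1$ only when $j=k=l$. The left side therefore equals $\sum_k|x_k|^2\operatorname{Re}x_k$.

Since $\sum|x_k|^2\le1$, for small $\delta$ there is $k$ with $\operatorname{Re}x_k\ge1-\delta^2/2-3K\delta$. For this $k$,
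$$\|w-a^k\|_2^2\le\delta^2+6K\delta .$$
This estimate passes to $M^\omega$ and proves the lemma. ∎

**Lemma 2.5.** *The algebra $D$ is maximal abelian in $M$, and the commutant of $H^\omega$ in $M^\omega$ is $D^\omega$. If $y=y^*\in M^\omega$ satisfies $E_{D^\omega}(y)=0$ and $yD^\omega y\subset D^\omega$, then $y=0$.*

*Proof.* An element $g\notin H$ has cyclic centraliser in $H$, so it has infinitely many $H$-conjugates. Together with (C), this gives the first sentence.

For $g,g'\notin H$, the set $\{h\in H:ghg'\in H\}$ is empty or is a coset of a cyclic group. Finitely many such cosets do not cover $\mathbb Z^2$. So if $x$ is finitely supported outside $H$, there is $h\in H$ with $E_D(xhx^*)=0$.

Approximating representatives of $y$ in $\|\cdot\|_2$ by such elements, we find $h\in H^\omega$ with $\|E_{D^\omega}(yhy)\|_1=0$. As $yhy\in D^\omega$, this means $yhy=0$. Since $y^2\in D^\omega$, we get $y^4h=y^2hy^2=0$. Hence $y=0$. ∎

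## 3. Amplifications

We first show that the group $H^\omega$ can be seen in any factor with the same ultrapower as $M$.

**Lemma 3.1.** *Let $N$ be a II$_1$ factor, and suppose that $M^\omega$ is identified with $N^\omega$. There are abelian groups $H_i$ and maps $\pi_i:H_i\to\mathcal U(N)$, with defects tending to $0$, such that $H^\omega=\prod\pi_i(H_i)$.*

*Proof.* Represent $a,b,s,t$ by unitaries $a_i,b_i,s_i,t_i$ of $N$. Define $\Phi_i$ on $\mathcal U(N)$ by the formula for $\Phi$ with these parameters. Then $\Phi(w)=\lim\Phi_i(w_i)$ for $w=(w_i)$. Put $S_i(\delta)=\{\Phi_i\le\delta\}$, a set which contains $1$.

Fix $\delta>0$. For most $i$, every element of $S_i(\delta_0)$ is within $1/5$ of $S_i(\delta)$. Otherwise, counterexamples would define a unitary $w$ with $\Phi(w)\le\delta_0$ at distance at least $1/5$ from $\mathbf G$, contradicting Lemma 2.4.

We may therefore choose $\delta_i\to0$ such that every element of $S_i(\delta_0)$ is within $1/5$ of $S_i:=S_i(\delta_i)$. Then $\prod S_i\subset\mathbf G$, and every element of $\mathbf G$ is within $1/5$ of $\prod S_i$. As $\mathbf G$ is $\sqrt2$-separated, $\prod S_i=\mathbf G$.

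By (U), there are $\eta_i\to0$ such that for all $w,w'\in S_i$:

- either $\|w-w'\|_2\le\eta_i$ or $\|w-w'\|_2\ge1$;
- $ww'$ and $w^*$ are within $\eta_i$ of elements of $S_i$;
- $\|[w,w']\|_2\le\eta_i$.

Assume $\eta_i<1/10$, which holds for most $i$. Being at distance less than $1$ is then an equivalence relation on $S_i$. Let $G_i$ be the quotient, which is countable because $L^2N$ is separable. Define $[w][w']$ as the class of an element of $S_i$ within $\eta_i$ of $ww'$.

This product is well defined and makes $G_i$ an abelian group. Indeed, each identity to be checked compares two elements of $S_i$ at distance at most $4\eta_i<1$. Any section $\sigma_i:G_i\to S_i$ has defect at most $2\eta_i$, and $\prod\sigma_i(G_i)=\mathbf G$.

Finally, put $H_i=G_i\times G_i$ and $\pi_i(g,g')=\sigma_i(g)\,s_i\sigma_i(g')s_i^*$. The groups $\mathbf G$ and $s\mathbf Gs^*$ commute, and their product is $H^\omega$. The conclusion follows from (U). ∎

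The next lemma turns an abelian commutant into non-amenability.

**Lemma 3.2.** *Let $N$ be a II$_1$ factor, and let $F\subset\mathcal U(N^\omega)$ be a finite set with abelian commutant. Let $\xi_i$ be vectors in an $N$-bimodule weakly contained in the coarse one. Suppose that $\|x\xi_i\|,\|\xi_ix\|\le\|x\|_2$ for all $x\in N$. If $\|u_i\xi_i-\xi_iu_i\|\to0$ for every $u=(u_i)\in F$, then $\|\xi_i\|\to0$.*

*Proof.* Fix $i$. There is a net of vectors $\eta\in\mathcal K$ whose coefficients $\langle x\eta y,\eta\rangle$ converge to those of $\xi_i$. Write $\langle x\eta,\eta\rangle=\tau(xh)$ and $\langle x\xi_i,\xi_i\rangle=\tau(xh_0)$, so that $h_0\le1$.

Then $h\to h_0$ weakly in $L^1(N)$. The coefficients of vectors of $\mathcal K$ form a convex set, so we may assume that $h\to h_0$ in norm, and likewise for the densities on the right. With $e=1_{[0,2]}(h)$,
$$\|(1-e)\eta\|^2=\tau((1-e)h)\le2\tau((1-e)(h-1))\le2\|h-h_0\|_1 .$$
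Define $e'$ in the same way on the right, and let $\eta_i=e\eta e'$ with $\eta$ far enough in the net. Then $\|x\eta_i\|,\|\eta_ix\|\le\sqrt2\|x\|_2$. Moreover, $\|\eta_i\|$ and the numbers $\|u_i\eta_i-\eta_iu_i\|$ are within $\varepsilon_i$ of their values for $\xi_i$.

Place copies $X,Y$ of $\eta_i$ in $N*L\mathbb F_\infty$, using disjoint sets of semicircular generators. They have norm at most $3$, and they are centred and free over $N$. Hence $XY^*\perp Y^*X$, and
$$\|[X,Y^*]\|_2^2\ge\|XY^*\|_2^2=\tau\big(E_N(X^*X)^2\big)\ge\|\eta_i\|^4 .$$

By Popa's embedding, there are $x_i,y_i\in N$ of norm at most $3$ that reproduce $\|[X,Y^*]\|_2$, $\|[u_i,X]\|_2$ and $\|[u_i,Y]\|_2$ up to $\varepsilon_i$. Then $x=(x_i)$ and $y=(y_i)$ commute with $F$. Thus $\lim\|\xi_i\|^2\le\|[x,y^*]\|_2=0$. ∎

We now use the tree to deform $M$. Let $\mathsf E$ be the set of edges of $T$, with a $\Gamma$-invariant orientation. Let $c(g)\in\mathbb Z^{(\mathsf E)}$ be the geodesic from $o$ to $go$, seen as a chain, and let $|g|$ be its length. Then $c(gh)=c(g)+gc(h)$. Put
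$$\widetilde M=L(\mathbb Z^{(\mathsf E)}\rtimes\Gamma)=L^\infty\big((-\pi,\pi)^{\mathsf E}\big)\rtimes\Gamma ,$$
where a chain $\zeta$ corresponds to the function $X\mapsto e^{\mathrm i\langle\zeta,X\rangle}$.

Let $(\alpha_\theta)_{\theta\in\mathbb R}$ be the flow that fixes $L^\infty((-\pi,\pi)^{\mathsf E})$ and sends $g$ to $e^{\mathrm i\theta\langle c(g),X\rangle}g$. It fixes $D$. Let $\beta$ be the automorphism that fixes $M$ and sends $X$ to $-X$. Then $\beta\alpha_\theta=\alpha_{-\theta}\beta$. We extend these maps to $\widetilde{\mathcal M}=\widetilde M\bar\otimes B(\ell^2)$.

The function $\gamma(\theta)=\sin(\pi\theta)/\pi\theta$ decreases from $1$ to $0$ on $[0,1]$, and $E_M(\alpha_\theta g)=\gamma(\theta)^{|g|}g$. So for $\theta\in[0,1]$ and $x=\sum g\otimes x_g\in L^2\mathcal M$,
$$\|\alpha_\theta x-x\|_2^2=2\sum_g\big(1-\gamma(\theta)^{|g|}\big)\|x_g\|_2^2\le2\|\alpha_\theta x-E_{\mathcal M}(\alpha_\theta x)\|_2^2.\tag{1}$$
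In particular, the left side is non-decreasing in $\theta$.

In the next two statements, $\rho$ is a homomorphism from an abelian group to $\mathcal U(q\mathcal Mq)$, with $q$ finite. We let $C$ be the algebra generated by its image, and we put $Q=C'\cap q\mathcal Mq$. We assume that for some $\theta_0\in(0,1]$,
$$\sup_g\|\alpha_{\theta_0}(\rho(g))-\rho(g)\|_2\le\eta .$$

**Lemma 3.3.** *If $z\in Q$ is a projection with $\operatorname{Tr}z>\eta^2$, then $Cz\prec D$.*

*Proof.* Suppose that $Cz\not\prec D$. Let $\mathcal G$ be the group of the elements $\rho(g)z$. We first record two consequences.

(a) *Every element of $z\widetilde{\mathcal M}z$ that commutes with $\mathcal G$ lies in $\mathcal M$.* Indeed, $L^2\widetilde M\ominus L^2M=\mathcal H_Z$, where $Z$ is the set of non-zero chains. The stabiliser of such a chain preserves a non-empty finite set of vertices. It thus fixes a vertex and is conjugate into $H$.

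(b) *No non-zero $v\in z\widetilde{\mathcal M}\alpha_1(z)$ satisfies $wv=v\alpha_1(w)$ for all $w\in\mathcal G$.* Indeed, $L^2\widetilde M$ with the right action twisted by $\alpha_1$ is $\mathcal H_Z$, where $Z=\mathbb Z^{(\mathsf E)}$ carries the action $g\cdot\zeta=g\zeta-c(g)$. The map $\zeta\mapsto\partial\zeta-\delta_o$ is equivariant, and its values are finitely supported functions on the vertices with sum $-1$. So the stabilisers again fix vertices.

For $\theta=2^{-k}\le\theta_0$ small enough and all $w\in\mathcal G$,
$$\|\alpha_\theta w-w\|_2\le\eta+\|\alpha_\theta z-z\|_2\le(\operatorname{Tr}z)^{1/2}.$$
Hence $\operatorname{Re}\operatorname{Tr}(w\alpha_\theta(w)^*)\ge\frac12\operatorname{Tr}z$. The element of least $2$-norm in the closed convex hull of the $w\alpha_\theta(w)^*$ is therefore non-zero. Its polar part $v$ satisfies $wv=v\alpha_\theta(w)$ for all $w\in\mathcal G$.

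By (a), $vv^*\in\mathcal M$, so $\beta(vv^*)=vv^*$. It follows that $v'=\alpha_\theta(\beta(v)^*v)$ is a non-zero partial isometry, and it satisfies $wv'=v'\alpha_{2\theta}(w)$. After $k$ such steps we contradict (b). ∎

The number $1$ in the next inequality is the trace of the unit of $D$. It is what detects the amplification.

**Proposition 3.4.** *Let $z_0$ be the largest central projection of $Q$ such that $Qz_0$ is abelian. There is a self-adjoint partial isometry $y\in q\mathcal Mq$ with*
$$E_Q(y)=0,\qquad yQy\subset Q,\qquad \operatorname{Tr}(y^2)\ge\operatorname{Tr}(z_0)-\eta^2-1 .$$

*Proof.* Take a maximal family of non-zero partial isometries $v_1,v_2,\dots$ of $\mathcal M$ such that the projections $v_lv_l^*$ are pairwise orthogonal and lie in $Qz_0$, and
$$f_l:=v_l^*v_l\in D,\qquad v_l^*Qv_l=Df_l .$$
Let $z=z_0-\sum v_lv_l^*$. We show that $Cz\not\prec D$, by the argument of [Po2, Theorem A.1].

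Suppose that $v$ and $\varphi:Cz\to Df$ witness $Cz\prec D$. Put $P=\varphi(Cz)'\cap fMf$. Then $vv^*\in Qz$ and $v^*v\in P$, and the algebra $v^*vPv^*v=v^*Qv$ is abelian.

In a finite von Neumann algebra, an abelian projection is equivalent to a projection of any given maximal abelian subalgebra [Kad]. Now $Df$ is maximal abelian in $P$. After multiplying $v$ on the right by a partial isometry of $P$, we may thus assume that $f'=v^*v$ lies in $D$. Then $v^*Qv=f'Pf'$ is abelian and contains $Df'$, so it equals $Df'$. This contradicts maximality.

Lemma 3.3 now gives $\sum_l\tau(f_l)\ge\operatorname{Tr}(z_0)-\eta^2$.

View the $f_l$ as subsets of the probability space underlying $D$. Since $\sum\tau(f_l)<\infty$, almost every point lies in finitely many of them. At each point, list the corresponding indices in increasing order, and pair the first with the second, the third with the fourth, and so on. At most one index is left over. Let $f_{kl}=f_{lk}\le f_kf_l$ be the set on which $k$ is paired with $l$, and put
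$$y=\sum_{k\ne l}v_kf_{kl}v_l^* .$$
This is a self-adjoint partial isometry, and $\operatorname{Tr}(y^2)\ge\sum_l\tau(f_l)-1$.

The $v_lv_l^*$ are orthogonal central projections of $Q$, so $E_Q(y)=0$. For $x\in Q$ we have $yxy=\sum_{k\ne l}v_kf_{kl}(v_l^*xv_l)v_k^*$. This lies in $Q$, because $v_l^*xv_l\in D$ and $v_kDv_k^*\subset Q$. ∎

*Proof of Theorem 0.1.* Fullness was shown in Example 2.3. Amplification commutes with ultrapowers, so $M^r\equiv M^{r'}$ implies that $M$ is equivalent to both $M^{r/r'}$ and $M^{r'/r}$. It thus suffices to prove that $M^\omega\cong(M^r)^\omega$ forces $r\le1$.

Write $N=M^r=p\mathcal Mp$ with $p\in D\bar\otimes B(\ell^2)$, so that the flow fixes $p$. Identify $M^\omega$ with $N^\omega$.

Take $\pi_i:H_i\to\mathcal U(N)$ from Lemma 3.1. Theorem 1.1 gives homomorphisms $\rho_i:H_i\to\mathcal U(q_i\mathcal Mq_i)$ with $\sup_g\|\rho_i(g)-\pi_i(g)\|_2\to0$. In particular $\|q_i-p\|_2\to0$, so $(x_i)\mapsto(px_ip)$ identifies $\prod_\omega q_i\mathcal Mq_i$ with $N^\omega$. Let $Q_i=\rho_i(H_i)'\cap q_i\mathcal Mq_i$. By (C) and Lemma 2.5,
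$$\textstyle\prod_\omega Q_i=D^\omega .\tag{2}$$

Let $z_i$ be the unit of the abelian summand of $Q_i$. The complementary summand contains a partial isometry $v$ with $v^2=0$ and $\operatorname{Tr}(v^*v)\ge\frac13\operatorname{Tr}(q_i-z_i)$. Since $D^\omega$ is abelian, (2) gives $\operatorname{Tr}z_i\to r$.

Represent the elements of $F_0\cup\{s\}$ by unitaries of $N$. Choose $\theta_i\in(0,1]$ so small that $\alpha_{\theta_i}$ moves each of the $i$-th representatives by at most $\varepsilon_i$ in $\|\cdot\|_2$. Let $w=(w_i)\in\mathbf G$ with $w_i\in\mathcal U(N)$, and put
$$\xi_i=\tfrac12\big(\alpha_{\theta_i}w_i-E_N(\alpha_{\theta_i}w_i)\big).$$
These are contractions in $L^2(p\widetilde{\mathcal M}p)\ominus L^2N$. This bimodule is weakly contained in the coarse one, since the stabilisers in part (a) of the proof of Lemma 3.3 are abelian. For $u=(u_i)\in F_0$,
$$2\|[u_i,\xi_i]\|_2\le\|[u_i,w_i]\|_2+2\varepsilon_i\to0 .$$
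The commutant of $F_0$ is the abelian algebra $A^\omega$. Lemma 3.2 and (1) therefore give $\|\alpha_{\theta_i}w_i-w_i\|_2\to0$.

By the choice of $\theta_i$, the same holds for every $w\in H^\omega=\mathbf G\,s\mathbf Gs^*$. By (U),
$$\eta_i:=\sup_{g\in H_i}\|\alpha_{\theta_i}(\rho_i(g))-\rho_i(g)\|_2\longrightarrow0 .$$

Apply Proposition 3.4 to $\rho_i$ to obtain $y_i$. By (2), the element $y=(y_i)$ satisfies the hypotheses of Lemma 2.5, so $y=0$. Hence
$$0=\lim\operatorname{Tr}(y_i^2)\ge\lim\big(\operatorname{Tr}z_i-\eta_i^2-1\big)=r-1 .\qquad∎$$

## 4. Baumslag–Solitar groups

When the chains are long, the base algebra contains central sequences. Every finite subset of the ultrapower then commutes with a large part of the ultrapower of the base, and we read an invariant from these commutants.

Let $M$ now be any II$_1$ factor. Let $A=L^\infty(X,\mu)$ be a quasi-regular abelian subalgebra which is the centre of $A'\cap M$, with $\mu$ given by the trace. For a non-singular partial automorphism $\varphi$ of $X$, write $\varphi(d)=d\circ\varphi^{-1}$ and
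$$I_\varphi=\{v\in1_{\operatorname{ran}\varphi}M1_{\operatorname{dom}\varphi}: vd=\varphi(d)v\ \text{ for all } d\in A\}.$$
By [MV, Section 2.3 and Proposition 3.1], there is a countable non-singular equivalence relation $\mathcal R=\mathcal R(A\subset M)$ on $X$ with two properties. If $\varphi\in[[\mathcal R]]$ has non-null domain, then $I_\varphi\ne0$. These spaces $I_\varphi$ span a dense subspace of $L^2M$.

**Definition 4.1.** Let $0<\lambda<1$. Such a pair $(M,A)$ is *of type $\lambda$* if:

1. $A'\cap M$ is of type II$_1$;
2. $\mathcal R$ is ergodic and hyperfinite of type III$_\lambda$;
3. there is a finite set $F_0\subset\mathcal U(M)$ such that $F_0'\cap M^\omega\subset A^\omega$ for every $\omega$.

**Example 4.2.** *For $2\le|m|<|n|$, the pair $(L(BS(m,n)),L\langle a\rangle)$ is of type $|m/n|$.*

*Proof.* The standing assumptions on $A$ and condition 2 are proved in [MV]. Condition 3 is Example 2.2.

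The algebra $P=\{a^n\}'\cap M$ contains $L\mathbb F_2$, so it is of type II$_1$. The algebra $A$ is generated by $a^n$ and a finite partition of unity $(p_j)$. Hence $A'\cap M=\bigoplus p_jPp_j$ is of type II$_1$. ∎

**Example 4.3.** *There is a pair of type $\lambda$ for every $\lambda\in(0,1)$.*

*Proof.* By [MV, Proposition 3.5], the hyperfinite relation of type III$_\lambda$ is $\mathcal R(A\subset P)$ for some quasi-regular inclusion $A\subset P$. Put $M=P*_A(A\bar\otimes L\mathbb F_2)$, and let $F_0$ be a basis of $\mathbb F_2$.

The conjugation representation of $\mathbb F_2$ on $L^2M\ominus L^2A$ is a direct sum of quasi-regular representations with cyclic or trivial stabilisers. So $F_0'\cap M^\omega=A^\omega$. In particular $A'\cap M$, which contains $L\mathbb F_2$, is of type II$_1$ with centre $A$.

Since $M$ is generated by $P$ and $A'\cap M$, the subalgebra $A$ is quasi-regular and the relation is unchanged [MV, Lemma 3.4]. As the relation is ergodic, $M$ is a factor [MV, Proposition 3.1]. ∎

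Fix a pair of type $\lambda$. By Krieger's uniqueness theorem [Kri], we may assume that $X=\{0,1\}^{\mathbb N}$ and that $\mathcal R$ is the tail relation. The measure $\mu$ is then equivalent to the product measure $\mathbb P$ for which $1$ is $\lambda$ times as likely as $0$ in each coordinate.

Each $x\in M$ has a spectral measure $\nu_x$ on $X\times X$ for the left and right actions of $A$. It satisfies
$$\|dx-xd'\|_2^2=\int|d(\xi)-d'(\xi')|^2\,d\nu_x(\xi,\xi')\qquad(d,d'\in A).$$
It is carried by $\mathcal R$, and its marginals are $E_A(xx^*)\mu$ and $E_A(x^*x)\mu$.

Let $B_k\subset A$ consist of the functions of the coordinates beyond the $k$-th, and let $Q_k=B_k'\cap M$. Let $\mathcal R_k$ be the relation of agreeing in those coordinates. Then $E_{Q_k}$ is the spectral projection of $\mathcal R_k$, so
$$\|x-E_{Q_k}(x)\|_2^2=\nu_x(\mathcal R\setminus\mathcal R_k)\longrightarrow0\qquad(k\to\infty).\tag{3}$$
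This is the form in which we use inner amenability: the whole unit ball of $B_k$ is asymptotically central.

Let $\mathbf B\subset M^\omega$ be abelian. We call $\kappa>0$ a *modulus* of $\mathbf B$ if there are projections $e,e'\in\mathbf B$, an isomorphism $\varphi:\mathbf Be\to\mathbf Be'$ with $\tau\circ\varphi=\kappa\tau$, and a non-zero $v\in e'M^\omega e$ such that $vd=\varphi(d)v$ for all $d\in\mathbf Be$. This notion depends only on the inclusion $\mathbf B\subset M^\omega$.

**Lemma 4.4.** *Let $F\subset\mathcal U(M^\omega)$ be a finite set containing $F_0$. Then $\lambda$ is a modulus of $\mathbf B=F'\cap M^\omega$.*

*Proof.* We have $\mathbf B\subset A^\omega$. By (3), there are integers $k_i$ such that each $u\in F$ is represented by contractions $u_i\in Q_{k_i}$.

Let $\varphi_j:\{\xi_j=0\}\to\{\xi_j=1\}$ change the $j$-th coordinate. For every finite measure $\nu\ll\mathbb P$,
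$$\big\|\lambda\,(\varphi_j)_*(\nu|_{\xi_j=0})-\nu|_{\xi_j=1}\big\|\longrightarrow0\qquad(j\to\infty).$$
Indeed, the difference vanishes for large $j$ when the density of $\nu$ depends on finitely many coordinates.

The relation $\mathcal R_{k_i}$ is the union of the graphs of finitely many maps that commute with $\varphi_j$ for $j>k_i$. So the same convergence holds for $\varphi_j\times\varphi_j$ and the measures $\nu_{u_i}$. Choose $j_i>k_i$ such that these norms, for $\mu$ and for all the $\nu_{u_i}$, are at most $\varepsilon_i$. Write $\psi_i=\varphi_{j_i}$, and let $e_i,e_i'$ be the indicators of its domain and range.

The projections $e=(e_i)$ and $e'=(e_i')$ lie in $\mathbf B$, and $\tau(e)=1/(1+\lambda)$. The $\psi_i$ define an isomorphism $\varphi:A^\omega e\to A^\omega e'$ with
$$\tau\circ\varphi=\lambda\tau,\qquad\|[\varphi(d),u]\|_2^2=\lambda\|[d,u]\|_2^2\quad(u\in F).$$
Hence $\varphi(\mathbf Be)=\mathbf Be'$.

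It remains to find $v$. Let $v_i$ be a maximal partial isometry in $I_{\psi_i}$. Let $z,z'\in A$ be the central supports, in $A'\cap M$, of $q=e_i-v_i^*v_i$ and $q'=e_i'-v_iv_i^*$.

If $\psi_i(z)z'\ne0$, then $z'I_{\psi_i}z\ne0$. As $I_{\psi_i}$ is a bimodule over $A'\cap M$, we then have $q'I_{\psi_i}q\ne0$. The polar part of a non-zero element of this space would extend $v_i$.

So $\psi_i(z)z'=0$. Thus $e_i-z\le v_i^*v_i$ and $\psi_i(z)\le v_iv_i^*$, which gives
$$\|v_i\|_2^2=\tau(e_i-z)+\tau(\psi_i(z))\ge\lambda\tau(e_i)-\varepsilon_i .$$
Therefore $v=(v_i)$ is non-zero. ∎

**Lemma 4.5.** *Every finite set $F\subset\mathcal U(M^\omega)$ containing $F_0$ lies in a finite set $F_1\subset\mathcal U(M^\omega)$ such that all moduli of $F_1'\cap M^\omega$ belong to $\lambda^{\mathbb Z}$.*

*Proof.* By (3), choose $k_i\to\infty$ such that $F$ commutes with $\mathbf B=\prod_\omega B_{k_i}$.

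*Construction of $F_1$.* The algebra $Q_k$ contains $A'\cap M$ and the spaces $I_\varphi$ for $\varphi\in[[\mathcal R_k]]$. It is therefore of type II$_1$ with centre $B_k$. Write $E=E_{B_k}$, and let $(p_l)$ be the partition of $X$ according to the first $k$ coordinates.

In $Q_k$, split $p_l=\sum_{l'}p_{ll'}$ into projections with $E(p_{ll'})=E(p_l)E(p_{l'})$. Choose a unitary $x_k\in Q_k$ with $x_kp_{ll'}x_k^*=p_{l'l}$ for all $l,l'$. Every $d\in A$ has the form $\sum d_lp_l$ with $d_l\in B_k$, and this gives $\tau(x_kdx_k^*d^*)=\|E(d)\|_2^2$. Hence
$$\|[x_k,d]\|_2^2=2\|d-E(d)\|_2^2 .$$
So $F_1=F\cup\{(x_{k_i})\}$ has commutant exactly $\mathbf B$.

*The moduli of $\mathbf B$.* Let $\kappa$ be a modulus, witnessed by $\varphi$ and by $v=(v_i)$ with $\|v_i\|\le1$. Write $B_{k_i}=L^\infty(X_i,\mu_i)$, where $X_i$ is the product of the coordinates beyond the $k_i$-th.

Let $\nu_i$ be the image of $\nu_{v_i}$ in $X_i\times X_i$. Its mass tends to $\|v\|_2^2>0$. Its marginals are $g_i\mu_i$ and $h_i\mu_i$, where $g_i=E_{B_{k_i}}(v_iv_i^*)\le1$ and $h_i=E_{B_{k_i}}(v_i^*v_i)\le1$.

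The measure $\nu_i$ is carried by the tail relation, so its conditional measures are atomic. Let $P_i(\xi,\xi')$ be the conditional probability of $\xi$ given $\xi'$, and $P_i'(\xi,\xi')$ that of $\xi'$ given $\xi$. Let $J_i(\xi,\xi')=d\mu_i(\xi)/d\mu_i(\xi')$ be the Radon–Nikodym cocycle. Comparing the two disintegrations of $\nu_i$ gives
$$J_i(\xi,\xi')=\frac{h_i(\xi')\,P_i(\xi,\xi')}{g_i(\xi)\,P_i'(\xi,\xi')}\qquad\nu_i\text{-a.e.}\tag{4}$$

We claim that $P_i\to1$ in $\nu_i$-measure. Since $\mathbf Bv\subset v\mathbf B$, remark (U) gives
$$\sup_{\|d\|_\infty\le1}\ \inf_{d'}\int|d(\xi)-d'(\xi')|^2\,d\nu_i\longrightarrow0 .$$
The infimum is the integrated conditional variance of $d(\xi)$ given $\xi'$. Take $d(\xi)=\prod_{j\in S}(-1)^{\xi_j}$, average over all subsets $S$ of $\{k_i+1,\dots,k'\}$, and let $k'\to\infty$. The averaged conditional variance tends to $1-\sum_\xi P_i(\xi,\xi')^2$. Hence $\int(1-P_i)\,d\nu_i\to0$, as claimed. In the same way, $v\mathbf B\subset\mathbf Bv$ gives $P_i'\to1$.

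Put $g=(g_i)$ and $h=(h_i)$. For $d\in\mathbf Be$,
$$\tau(hd)=\tau(vdv^*)=\tau(\varphi(d)g)=\kappa\,\tau(d\,\varphi^{-1}(g)).$$
So $h=\kappa\varphi^{-1}(g)$, and thus $vh=\kappa gv$. This says that $\int|\kappa g_i(\xi)-h_i(\xi')|^2d\nu_i\to0$. Also $\nu_i\{g_i(\xi)\le\delta\}\le\delta$ for every $\delta>0$. Therefore $h_i(\xi')/g_i(\xi)\to\kappa$ in $\nu_i$-measure. By (4), $J_i\to\kappa$ in $\nu_i$-measure.

On the other hand, $k_i\to\infty$. The reverse martingale theorem and the zero–one law show that the density of $\mu_i$ with respect to the product measure tends to $1$ in $L^1$. As both marginals of $\nu_i$ are dominated by $\mu_i$, this density tends to $1$ in $\nu_i$-measure in each variable. The Radon–Nikodym cocycle of the product measure takes its values in the closed subgroup $\lambda^{\mathbb Z}$ of $\mathbb R_+^*$. Hence $\kappa\in\lambda^{\mathbb Z}$. ∎

**Proposition 4.6.** *If $(M_1,A_1)$ and $(M_2,A_2)$ are of types $\lambda_1$ and $\lambda_2$, and $M_1\equiv M_2$, then $\lambda_1=\lambda_2$.*

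*Proof.* Identify $M_1^\omega$ with $M_2^\omega$, and let $F$ be the union of the two sets $F_0$. Lemma 4.5, applied to $M_1$, gives a finite set $F_1\supset F$ whose commutant has all its moduli in $\lambda_1^{\mathbb Z}$. By Lemma 4.4, applied to $M_2$, the number $\lambda_2$ is one of these moduli.

So $\lambda_2\in\lambda_1^{\mathbb Z}$, and by symmetry $\lambda_1\in\lambda_2^{\mathbb Z}$. As both numbers lie in $(0,1)$, they are equal. ∎

*Proof of Theorem 0.2.* Combine Example 4.2 with Proposition 4.6. ∎

*Proof of Corollary 0.3.* The amplifications in Theorem 0.1 are full, which proves the first assertion.

The factors of Example 4.3 are pairwise non-equivalent by Proposition 4.6. By (3), the indicators of the sets $\{\xi_j=0\}$ form a central sequence whose traces tend to $1/(1+\lambda)$, so these factors have property Gamma. Their central sequence algebras lie in the abelian algebra $A^\omega$, so they are not McDuff. ∎
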